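\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,eucal}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\FI}{\mathbf{FI}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
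\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cost}{cost}

\title{Noetherianity of twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13E05, 13A50, 13D45, 14E15}

\begin{document}

\begin{abstract}
We prove that every finitely generated twisted commutative algebra over a field of characteristic~$0$ is noetherian. This is the analogue of Hilbert's basis theorem for polynomial representations of the infinite general linear group.
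\end{abstract}

\maketitle

\section{Introduction}

Hilbert's basis theorem says that, over a polynomial ring in finitely many variables, a submodule of a finitely generated module is finitely generated. The classical finiteness theorems for syzygies, regularity and local cohomology rest on it. The corresponding theory for $\FI$-modules \cite{NSS2} likewise uses their noetherian property \cite{Sn1,CEF}. In characteristic~$0$, $\FI$-modules are the modules over the simplest twisted commutative algebra. Here we prove the basis theorem for all twisted commutative algebras.

We first fix terminology. Let $\bk$ be a field of characteristic~$0$. A representation of $\GL=\bigcup_n \GL_n(\bk)$ is {\bf polynomial} if it is a direct sum of Schur functors $\mathbf{S}_\lambda(\bk^\infty)$. A {\bf twisted commutative algebra} (tca) is a commutative $\bk$-algebra $A$ on which $\GL$ acts by automorphisms, forming a polynomial representation. An {\bf $A$-module} is required to carry a compatible polynomial action. An algebra or module is {\bf finitely generated} if it is generated by finitely many orbits. We say that $A$ is {\bf noetherian} if all submodules of finitely generated $A$-modules are finitely generated. Under Schur--Weyl duality, $\FI$-modules correspond to $\Sym(\bk^\infty)$-modules.

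Our main result is the following.

\begin{theorem} \label{thm:main}
Every finitely generated tca over a field of characteristic~$0$ is noetherian.
\end{theorem}

In particular, a finitely generated module has a resolution by finitely generated free modules. Evaluating such a resolution on $\bk^n$ gives:

\begin{corollary}
Let $P$ be a polynomial functor of finite length, and let $I_n \subset \Sym(P(\bk^n))$ be homogeneous ideals that are compatible with all linear maps $\bk^n \to \bk^{n'}$. For each $i \ge 0$, the degrees occurring in $\Tor_i(I_n,\bk)$ are bounded independently of $n$.
\end{corollary}

For example, the ideal of the closure of the set of degree $d$ forms of strength $\le r$ is generated in degrees bounded in terms of $d$ and $r$ alone. The same holds for tensors of bounded partition rank.

\begin{remark}
Whether Theorem~\ref{thm:main} holds has been a central question in the subject; see \cite[\S 1]{BDES} and \cite{CDS}. It was known for tca's generated in degree~$1$ \cite{Sn1}, and for certain tca's generated in degree~$2$, such as $\Sym(\Sym^2\bk^\infty)$ \cite{NSS1}. In general, Draisma \cite{Dr} proved the ascending chain condition for radical ideals. We use his theorem, together with Snowden's observation \cite{Sn2} that super vector spaces detect nilpotence in a tca.
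\end{remark}

\begin{remark}
The hypothesis on $\bk$ cannot be dropped: Ganapathy \cite{Ga} found non-noetherian $\GL$-algebras in characteristic~$2$. On the other hand, the theorem does extend to finitely generated skew-commutative algebras, since these are finite over their even parts.
\end{remark}

\subsection*{Overview of proof}

Given a submodule of a free module, one can find a finitely generated submodule that agrees with it generically on the support of the quotient. The problem is thus to control the torsion in a finitely presented module. After a resolution of singularities, this becomes the question of whether a zeroth local cohomology group vanishes in large degrees. In finite dimensions one could argue by descending induction on cohomological degree, as in Serre's theorem. Here there is no top degree to start from.

We replace this induction with an estimate on Fock space that is independent of the number of variables. It shows that a free complex which resolves a sufficiently regular sheaf is exact in high homological and internal degrees. The estimate is modelled on Witten's Laplacian \cite{Wi}, and is close in spirit to Arveson's work on graded Hilbert modules \cite{Ar}.

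To apply the estimate, we need a certain smooth variety to be log smooth over its image in a projective space. We arrange this by degenerations. The other components that appear lie over smaller closed sets, and Draisma's theorem allows us to handle them by induction. Each degeneration can add a new projective factor, so we work with multigraded modules throughout.

The resolution theorem that we need is proved by adapting the weighted algorithm of Abramovich--Temkin--W\l odarczyk \cite{ATW1,ATW2} and McQuillan \cite{Mc}, in the forms given in \cite{Wl,Br}. We treat variables in order of decreasing degree, which makes the algorithm terminate in infinite dimensions. The statement parallels the toroidalization theorem of \cite{AK}. The possibility of resolving singularities in this setting was raised in \cite{CDD}.

\subsection*{Outline of paper}

Section~\ref{sec:prelim} sets up the geometry. Section~\ref{sec:complex} contains the estimate, and Section~\ref{sec:res} the resolution theorem; these two sections are independent of each other. Theorem~\ref{thm:main} is deduced from them in Section~\ref{sec:main}.

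\section{Preliminaries on $\GL$-schemes} \label{sec:prelim}

A counterexample to Theorem~\ref{thm:main} would be defined over a countable field, and would remain a counterexample over $\bC$. We therefore take $\bk=\bC$.

\subsection{Charts and points}

Let $\bV=\bC^{\infty|\infty}$, with even basis $e_1,e_2,\ldots$ and odd basis $\bar e_1,\bar e_2,\ldots$. Put $\fg=\bigcup_n \mathfrak{gl}(n|n)$ and $G=\GL\times\GL$. Unless stated otherwise, we evaluate polynomial functors on $\bV$. This loses nothing, since the $\mathbf{S}_\lambda(\bV)$ are simple and pairwise non-isomorphic. Thus tca's become supercommutative rings, and the sign rule is always in force. Ideals and submodules are assumed to be stable under $\fg$ unless another group is specified.

For $u \ge 0$, let $\bV_u$ be spanned by the $e_i$ and $\bar e_i$ with $i>u$, and define $\fg(u)$ and $G(u)$ accordingly. A {\bf $u$-representation} is a direct sum of modules $\mathbf{S}_\lambda(\bV_u)$ and their parity shifts. These form a semisimple category, and they are graded by $|\lambda|$, which we call the {\bf degree}. Elements of degree $0$ are said to have {\bf level} $u$. A $u$-representation is also a $(u+1)$-representation, and this preserves finite length, so we may always raise the level. The letters $E,N,Q,W$ denote representations of finite length.

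A {\bf $\GL$-scheme} is a stable locally closed subsuperscheme of some $\bP(Q)=\Proj\Sym(Q)$. Its {\bf reduction}, obtained by killing all nilpotents, is an ordinary scheme with an action of $G$. A {\bf chart} of level $u$ is an affine open set defined by the non-vanishing of an even homogeneous element of level $u$. Its ring is a $u$-representation, generated as an algebra by a subrepresentation of finite length. The degree $0$ part is a noetherian superalgebra, and so a $\fg(u)$-stable ideal generated in bounded degree is finitely generated, in the equivariant sense.

A {\bf point} always means a $\bC$-point $x$ at which all functions of positive degree vanish, for some level. To localize or complete a chart at $x$ is to do so to its degree $0$ part. Nakayama's lemma then applies, and completion is faithfully flat.

We use three known results. In (a) and (c), the cited theorems are applied to reductions, with $\GL$ embedded diagonally in $G$.

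\begin{theorem} \label{thm:known}
\begin{enumerate}
\item[(a)] \cite{Dr} The $G(u)$-stable closed subsets of a $\GL$-scheme, or of a chart of level $u$, satisfy the descending chain condition.
\item[(b)] \cite{Sn2} Let $I$ and $\fa$ be ideals of a tca, with $\fa$ finitely generated. If $V(I)\subset V(\fa)$, after evaluating on $\bV$, then $I$ contains a power of $\fa$.
\item[(c)] \textup{(Generic freeness; see \cite[\S 2]{CDS}.)} A finitely generated equivariant module on an irreducible reduction is free on some non-empty chart.
\end{enumerate}
\end{theorem}

Every non-empty $G(u)$-stable locally closed set contains a point, as one sees by looking at the degree $0$ part of a chart. By (a), if we assign an open neighborhood to each point of such a set, then the $G(u)$-translates of finitely many of these cover it. We refer to this as {\bf quasi-compactness}. Also, a stable closed set has finitely many irreducible components, they are stable, and each is the zero set of a finitely generated ideal.

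Suppose that a quasi-coherent ideal on a $G(u)$-stable open set is $\fg$-stable and finitely generated on charts. It then extends to a finitely generated ideal of the homogeneous coordinate ring. Indeed, by quasi-compactness, a local generator lies in the ideal everywhere after multiplying by a high power of the function defining its chart, and finitely many charts suffice. The same applies to subsheaves of the sheaf of a module.

We only blow up finitely generated ideals. A composite of blow-ups is again a blow-up: if $I'$ is an ideal on the blow-up of $I$, then $I'I^n$ is generated by an ideal $I''$ on the base for $n\gg0$, and we can blow up $II''$.

For a representation $M$, let $M[E]$ be the polynomial functor
\[
U \mapsto \Hom_{\GL(U')}\big(E(U'),\,M(U\oplus U')\big),
\]
where $U'$ is infinite dimensional. The functor $M\mapsto M[E]$ is exact and right adjoint to $-\otimes E$. If $A=\Sym(Q)$, it takes $A$-modules to $A$-modules, and it preserves the class of finitely generated free modules $A\otimes E'$.

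\subsection{Smoothness}

A morphism $Y\to Z$ is {\bf smooth} if, on suitable charts around each point, $\cO_Y=\cO_Z\otimes_{B}B'\otimes\Sym(Q)$. Here $B\to B'$ is the map on degree $0$ parts, which is required to be smooth. A {\bf manifold} is a $\GL$-scheme that is smooth over $\bC$. At a point $x$ of a manifold, a subrepresentation of $\fm_x$ mapping isomorphically to $\fm_x/\fm_x^2$ is a system of {\bf coordinates}.

The following facts follow from their finite dimensional versions and Nakayama's lemma. A map of manifolds is smooth near a point if and only if it is injective on cotangent spaces there. A closed submanifold is locally cut out by part of a coordinate system. A function on a connected manifold vanishes if its Taylor series at one point does.

A stable closed set has a largest stable ideal vanishing on it. When the set is irreducible, we call the resulting $\GL$-scheme {\bf prime}. On a non-empty open subset of a prime scheme, a $\fg$-stable ideal consisting of nilpotents is zero, since its inverse image in the homogeneous coordinate ring is stable and vanishes on the whole set. For the same reason, every non-empty open subset is schematically dense.

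\begin{proposition} \label{prop:generic}
Let $Z$ be prime.
\begin{enumerate}
\item[(a)] A finitely generated $\cO_Z$-module $M$ is free on some non-empty chart.
\item[(b)] A dense open subset of $Z$ is a manifold.
\item[(c)] A morphism from a manifold $Y$ to $Z$ is smooth over a dense open subset of $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take a point near which $M$ is free on the reduction, and lift the fiber to $E\subset M$. On a smaller chart, $\cO_Z\otimes E\to M$ is surjective, and the elements of its kernel have nilpotent coefficients. By the Leibniz rule, these coefficients generate a $\fg$-stable ideal. They therefore vanish.

(b) Take a point $x$ near which $\Omega_Z$ is free. Choose equations of $Z$ whose differentials form a basis of the conormal space at $x$. Near $x$, they define a smooth scheme $H\supset Z$ with $\Omega_H|_Z=\Omega_Z$. The ideal of $Z$ in $H$ is thus closed under differentiation, and so it is zero.

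(c) Suppose that a component $\Sigma$ of the non-smooth locus dominates $Z$, and give $\Sigma$ its prime structure. The kernel of $\cO_Z\to\cO_\Sigma$ is stable and consists of nilpotents, so it is zero. Take a point $x\in\Sigma$ near which $\Sigma$ and $Z$ are smooth and $\Omega_{\Sigma/Z}$ is free. There are then coordinates $Q'\oplus Q''$ on $\Sigma$ such that $Q'$ is part of a coordinate system on $Z$ and $dQ'$ generates the image of $\Omega_Z$. Functions on $Z$ are killed by the derivatives along $Q''$, and so $\cO_Z\to\cO_{\Sigma,x}/(Q'')$ is still injective.

At each finite level, it follows that $Z$ has no more even coordinates than $Q'$, by transcendence degree. It has no more odd ones either, since their product is non-zero. Thus $Q'$ is a full coordinate system on $Z$, and $Y\to Z$ is smooth at $x$, a contradiction.
\end{proof}

A {\bf boundary} on a manifold $Y$ is a finite set of stable connected effective Cartier divisors $D_1,\ldots,D_r$ whose local equations at each point are part of a coordinate system. These equations are even, and can be taken of degree $0$. The complement of the boundary is the {\bf interior}. The boundary defines a smooth map from $Y$ to the stack $\cB_Y=[\bA^r/\bG_m^r]$. Each $D_i$ inherits a boundary.

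An ideal is {\bf monomial} if it is a product of powers of the ideals of the $D_i$. A morphism $Y\to Z$ is monomial if monomial ideals pull back to monomial ideals; it then induces a map $\cB_Y\to\cB_Z$. Following \cite{Ol}, we call it {\bf log smooth} if $Y\to Z\times_{\cB_Z}\cB_Y$ is smooth. Equivalently, it is injective on the fibers of the sheaves of logarithmic differentials. All our stacks are quotients by tori, and statements about them can be read as equivariant statements about torsors.

\section{A result on free complexes} \label{sec:complex}

\subsection{Statement}

Let $A=\Sym(Q_1\oplus\cdots\oplus Q_p)$, with its $\bZ^p$-grading by {\bf multidegree}; modules are graded in this section. Put $A_j=\Sym(Q_1\oplus\cdots\oplus Q_j)$, and let $\partial_j\colon A\to A\otimes Q_j$ be differentiation in the variables $Q_j$. Let $\fb$ be the ideal generated by $Q_1\cdots Q_p$, and put $U=\Spec(A)\setminus V(\fb)$.

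The {\bf sheaf} of a module $M$ is its restriction to $U$. We also regard it as a sheaf on $\bP_1\times\cdots\times\bP_p$, where $\bP_j=\bP(Q_j)$. An element of $M$ is {\bf torsion} if it vanishes on $U$, and the torsion elements form the submodule $\rH^0_\fb(M)$. By Theorem~\ref{thm:known}(b), a torsion element is killed by a power of $\fb$.

A sequence of multidegrees $(k_1,\ldots,k_p)$ is {\bf admissible} if each $k_j$ tends to infinity and each ratio $k_{j+1}/k_j$ is bounded. A module is {\bf negligible} if it eventually vanishes along every admissible sequence. A sheaf is {\bf defective} if it is the sheaf of a finitely generated module $M$ for which $\rH^0_\fb(M)$ is not negligible.

\begin{definition} \label{def:tame}
Let $W_j\subset A_j$ be graded subrepresentations, put $W=\bigoplus W_j$, and let $r\ge0$. A sheaf $\cF$ is {\bf $(W,r)$-tame} if it is killed by $W$ and if, for each point $x\in U$ in its support, there are a level $u$ and $u$-subrepresentations $N_j\subset W_j$ such that:
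\begin{enumerate}
\item[(a)] the map $N_j\to Q_j$ given by evaluating $\partial_j$ at $x$ is injective for each $j$;
\item[(b)] $\cF_x$ has a resolution of length $\le r$ by finitely generated free $A_x/(N)$-modules, where $N=\bigoplus N_j$.
\end{enumerate}
\end{definition}

\begin{theorem} \label{thm:tame}
Suppose that $\cF$ is $(W,r)$-tame, and that it has resolutions by finitely generated free modules on charts of $U$. Then $\cF$ is not defective.
\end{theorem}

We will deduce this from the following proposition.

\begin{proposition} \label{prop:exact}
There is an integer $i_0=i_0(p,r)\ge1$ with the following property. Let $(C,d)$ be a complex of finitely generated free modules, in homological degrees $\ge0$, whose restriction to $U$ resolves a $(W,r)$-tame sheaf. Suppose that the multiplication map $W\otimes C\to C$ is null-homotopic. Then $\rH_i(C)$ is negligible for all $i\ge i_0$.
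\end{proposition}

\subsection{Operators on Fock space}

Let $C$ be as in the proposition. Suppose that $\rH_i(C)$ is non-zero in the multidegrees $\chi(m)$ of an admissible sequence. Choose $n(m)$ such that this remains true after evaluating on the even space $\bC^{n(m)}$.

Passing to a subsequence, we may assume that each $k_{j+1}/k_j$ converges. Divide the indices into consecutive blocks $\ell=1,\ldots,s$, putting $j$ and $j+1$ in the same block if this limit is positive. We write $Q_\ell$, $W_\ell$, $N_\ell$, $\partial_\ell$ for sums over a block. Condition~(a) of Definition~\ref{def:tame} still holds for blocks, by triangularity. Put $\hbar_\ell=1/k_j$, where $j$ is the first index of block $\ell$. Then $\hbar_\ell\to0$ and $\hbar_\ell/\hbar_{\ell+1}\to0$.

Give each $E(\bC^n)$ the Hermitian form coming from an embedding of $E$ in a sum of tensor powers. An equivariant map $E\to E'$ is induced by a linear combination of permutations, so its norm is bounded independently of $n$. Give $A(\bC^{n(m)})$ the Fock form: if $x$ belongs to an orthonormal basis of $Q_\ell$, then the adjoint of multiplication by $x$ is $\hbar_\ell\,\partial/\partial x$. For graded $E$, put
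\[
H_m(E)=(A\otimes E)_{\chi(m)}(\bC^{n(m)}).
\]
The multiplication map $x_j\colon H_m(Q_j\otimes E)\to H_m(E)$ is bounded independently of $m$. In fact, $x_jx_j^*=\hbar_\ell(k_j+O(1))$ converges to a positive scalar.

An {\bf elementary operator} is a fixed linear combination of composites of the $x_j$, equivariant maps $E\to E'$, and their adjoints. Elementary operators are uniformly bounded, and they include all maps of finitely generated free modules. We tensor them with identity maps without comment. In a commutator, the two operators are understood to act on the same copy of $A$ and on different factors $E$.

The only basic commutators that do not vanish are the $[x_j^*,x_j]$, and these are $\hbar_\ell$ times an isometry. Let $\phi$ and $\phi'$ be maps of free modules, where $\phi$ involves only variables in blocks $\le\ell$. Moving the $x_j^*$ past the $x_j$, we find
\begin{equation} \label{eq:wick}
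[\phi^*,\phi']=\hbar_\ell\,(\partial_\ell\phi)^*(\partial_\ell\phi')+o(\hbar_\ell)
\end{equation}
in operator norm. Similarly, the commutator of $\phi$ or $\phi^*$ with any elementary operator is $O(\hbar_\ell)$.

Let $H(E)$ be the Hilbert space ultraproduct of the $H_m(E)$ with respect to a non-principal ultrafilter. On these spaces, elementary operators acting on different factors commute. Let $\mu_\ell\colon A\otimes W_\ell\to A$ be multiplication, and let $H^0(E)\subset H(E)$ be the common kernel of the $\mu_\ell^*$. Elementary operators preserve these subspaces, and $\mu_\ell$ vanishes on them because $[\mu_\ell^*,\mu_\ell]=0$.

The complex $C\otimes E$ thus gives a complex of Hilbert spaces $H^0$. Let $\cH_j(E)$ be its space of $j$-cycles modulo the closure of the boundaries. We identify this with $\ker d\cap\ker d^*$, and write $\cH_j$ when $E$ is trivial. Choose homotopies $\psi_\ell$ with $d\psi_\ell+\psi_\ell d=\mu_\ell$, and put
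\[
a_\ell=\partial_\ell d,\qquad J_\ell=\partial_\ell\mu_\ell,\qquad \iota_\ell=J_\ell^*a_\ell,\qquad \nu=\sum_\ell\psi_\ell\iota_\ell .
\]
Thus $a_\ell\colon C_j\to C_{j-1}\otimes Q_\ell$ represents the Atiyah class. All of these operators act on the spaces $\cH$. We have $\iota_\ell\colon\cH_j(E)\to\cH_{j-1}(W_\ell\otimes E)$, and $\nu$ is an endomorphism of $\cH_j(E)$.

Differentiating $d^2=0$ twice shows that the $a_\ell$ anticommute on $\cH$. Differentiating the homotopy relation gives $a_\ell\psi_{\ell'}+\psi_{\ell'}a_\ell=\partial_\ell\mu_{\ell'}$ on $\cH$. Therefore
\begin{equation} \label{eq:iota}
\iota_\ell\,\nu=(\nu+J_\ell^*J_\ell)\,\iota_\ell+\sum_{\ell'>\ell}J_\ell^*(\partial_\ell\mu_{\ell'})\,\iota_{\ell'} .
\end{equation}

\begin{lemma} \label{lem:transfer}
Consider a finite system of linear equations of the form $\sum\phi\sigma\phi'=\alpha$, where $\phi,\phi',\alpha$ are given maps of finitely generated free modules and the $\sigma$ are unknown. Suppose that for each point $x\in U$ the system has a $\fg(u)$-equivariant solution over the completion $\widehat A_x$, for some level $u$. Then it has a solution by elementary operators on the spaces $H(E)$.
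\end{lemma}

\begin{proof}
By faithful flatness, there is an $h\in A$ of level $u$, with $h(x)\ne0$, such that the system with right side $h\alpha$ has a $\fg(u)$-equivariant solution over $A$. Restricting a map $\sigma\colon A\otimes E\to A\otimes E'$ to $E(\bV_u)$ gives an element of level $u$ of the module $(A\otimes E')[E]$.

The left side of the system defines a map between sums of such modules, and we have shown that $h$ kills the class of $\alpha$ in its cokernel. This class is therefore torsion, and so it is killed by some $\fb^n$. Put $B=(Q_1\otimes\cdots\otimes Q_p)^{\otimes n}$, and let $f\colon A\otimes B\to A$ be multiplication. By semisimplicity and adjunction, there are maps $\tilde\sigma\colon A\otimes B\otimes E\to A\otimes E'$ solving the system with right side $\alpha f$. On $H$, the operator $ff^*$ is a positive scalar $c$, and $f^*$ commutes with the $\phi'$. Thus $\sigma=c^{-1}\tilde\sigma f^*$ is a solution.
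\end{proof}

Define integers by descending induction:
\[
n_{s+1}=1,\qquad t_\ell=n_{\ell+1}+r,\qquad n_\ell=n_{\ell+1}+2t_\ell .
\]
Since $s\le p$, we can choose $i_0\ge n_1+r$ depending only on $p$ and $r$.

\begin{lemma} \label{lem:below}
Let $i\ge i_0$. If $v$ runs through a bounded sequence in $\cH_i$ and $\iota_\ell v\to0$ for all $\ell$, then $v\to0$.
\end{lemma}

\begin{proof}
Write $a_\ell^t\colon C_i\to C_{i-t}\otimes Q_\ell^{\otimes t}$ for the $t$-fold composite, and $J_\ell^{(q)}$ for $J_\ell$ acting on the $q$th factor. We claim that there are identities
\begin{equation} \label{eq:cert}
a_\ell^{t_\ell}\equiv\sum_qJ_\ell^{(q)}\rho_q+\sum_{\ell'>\ell}\sigma_{\ell\ell'}\,a_{\ell'}^{t_{\ell'}},
\qquad
\mathrm{id}\equiv\sum_\ell\sigma_\ell\,a_\ell^{t_\ell}
\end{equation}
on $C_i$. Here $\equiv$ means equality up to a term $d\eta+\eta'd+\sum\mu_\ell\eta_\ell$, and each $\sigma$ satisfies an equation $\sigma d=d\sigma'+\sum\mu_\ell\sigma'_\ell$. These conditions are linear in the unknown maps, so by Lemma~\ref{lem:transfer} we may work over $\widehat A_x$. Off the support of the sheaf, $C$ is contractible and there is nothing to prove. The $a_\ell$ are natural up to homotopy, so we may replace $C$ by any other free resolution.

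The space $N$ is part of a coordinate system at $x$, so $\widehat A_x\to\widehat A_x/(N)$ has a section. Use it to lift the resolution in Definition~\ref{def:tame}(b) to a complex $R$, and take $C$ to be the tensor product of $R$ with the Koszul complex on $N$. Modulo $(N)$, this is $\bigwedge N\otimes R$ with the differential of $R$, and
\[
a_\ell=\sum_{y\in N_\ell}c_y\otimes\partial_\ell y+\sum_{\ell'>\ell}\ \sum_{y\in N_{\ell'}}c_y\otimes\partial_\ell y+\tau_\ell .
\]
Here $y$ runs over bases, $c_y$ is contraction with the dual basis vector, and $\tau_\ell$ acts on $R$ and lowers its homological degree. All three terms are chain maps. The contractions anticommute with all of them, and a product with more than $r$ factors $\tau$ vanishes. Write $b_\ell$ for the sum of the last two terms. Each non-zero term of a product of $t_\ell$ factors $b_\ell$ contains at least $n_{\ell+1}$ contractions from blocks $>\ell$.

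We show by descending induction that the $n_\ell$-fold contraction along blocks $\ge\ell$ has the form $\sum_{\ell'\ge\ell}\sigma_{\ell'}a_{\ell'}^{t_{\ell'}}$, where the $\sigma_{\ell'}$ are chain maps. By the inductive hypothesis, it suffices to treat a product of $2t_\ell$ contractions from block $\ell$. By Definition~\ref{def:tame}(a), the map $\partial_\ell$ on $N_\ell$ has a left inverse, so these contractions are components of $a_\ell-b_\ell$. Substitute this for one contraction at a time, moving $a_\ell$ to the right of the remaining contractions and $b_\ell$ to their left. Each resulting term either has $t_\ell$ factors $a_\ell$ on the right, or has $t_\ell$ factors $b_\ell$. In the second case, move the contractions in these factors to the right and apply the inductive hypothesis.

The first identity in \eqref{eq:cert} now follows by expanding $a_\ell^{t_\ell}$, since the first term of $a_\ell$ factors through $J_\ell$. For the second, note that $C_i$ lies in the summand $\bigwedge^{\ge n_1}N\otimes R$, on which the $n_1$-fold contraction is a split injection of complexes. This proves the claim.

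We now show that $z=a_\ell^{t_\ell}v$ tends to $0$ in $\cH_{i-t_\ell}(Q_\ell^{\otimes t_\ell})$, by descending induction on $\ell$. The class $z$ is alternating in the factors $Q_\ell$, and applying $J_\ell^*$ to one of them gives $a_\ell^{t_\ell-1}\iota_\ell v$. So $J_\ell^{(q)*}z\to0$ for all $q$. These operators commute with $d$ and $d^*$, so the same holds for the representative of $z$ in $\ker d\cap\ker d^*$. Apply the first identity to $v$ and pair with this representative. The $\sigma$ preserve boundaries, and so we find $\|z\|^2\to0$. The second identity now gives $v\to0$.
\end{proof}

\begin{lemma} \label{lem:spectrum}
The spectrum of $\nu$ on $\cH_j(E)$ lies in $[0,\infty)$. For $i\ge i_0$, its spectrum on $\cH_i$ lies in $(0,\infty)$.
\end{lemma}

\begin{proof}
We use induction on $j$; for $j=0$ we have $\nu=0$. Suppose that $\lambda\notin(0,\infty)$ and that $(\nu-\lambda)v\to0$ for a sequence of unit vectors $v$. We show that $\iota_\ell v\to0$ by descending induction on $\ell$.

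Put $\Gamma=J_\ell^*J_\ell$. This is a non-negative self-adjoint operator commuting with $\nu$, and \eqref{eq:iota} gives $(\nu+\Gamma-\lambda)\iota_\ell v\to0$. Let $c>0$. On the spectral subspace $\Gamma\ge c$, the operator $\nu+\Gamma-\lambda$ is invertible, by the inductive hypothesis. So the component of $\iota_\ell v$ in this subspace tends to $0$. The other component of $\iota_\ell v=J_\ell^*a_\ell v$ has norm at most $\sqrt c\,\|a_\ell\|$. As $c$ is arbitrary, $\iota_\ell v\to0$.

It follows that $\nu v\to0$, and so $\lambda=0$. On $\cH_i$ with $i\ge i_0$, this too is impossible, by Lemma~\ref{lem:below}. The result follows, since each boundary point of the spectrum is an approximate eigenvalue.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Let $i\ge i_0$, and return to the finite dimensional spaces $H_m$. Put
\[
h=\sum_\ell\hbar_\ell^{-1}\psi_\ell\mu_\ell^*,\qquad X=\sum_\ell\hbar_\ell^{-1}\mu_\ell\mu_\ell^* .
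\]
By \eqref{eq:wick},
\[
L:=dh+hd=X+\sum_\ell\hbar_\ell^{-1}\psi_\ell[\mu_\ell^*,d]=X+\nu+o(1).
\]
The operator $X$ is non-negative, and $\|\mu_\ell^*e^{-tX}\|\le(\hbar_\ell/t)^{1/2}$ for $t>0$. For elementary $\phi$ we have
\[
[X,\phi]=\sum_\ell\hbar_\ell^{-1}\big(\mu_\ell[\mu_\ell^*,\phi]+[\mu_\ell,\phi]\mu_\ell^*\big),
\]
and the commutators on the right are $O(\hbar_\ell)$. Therefore
\[
[e^{-tX},\phi]=-\int_0^te^{-(t-t')X}[X,\phi]\,e^{-t'X}\,dt'=O\big((t\hbar_s)^{1/2}\big).
\]
Fix $t>0$, and expand $e^{-tL}$ by Duhamel's formula as a series in $L-X$. The series converges uniformly in $m$, and the last estimate shows that $e^{-tL}-e^{-t\nu}e^{-tX}\to0$ in norm. Moreover, $e^{-tX}$ induces a contraction $P_t$ on the ultraproduct, which commutes with $d$ and has image in $H^0$.

Since $\rH_i(C)$ is non-zero, for each $m$ there is a cycle $v_m$ of norm $1$ orthogonal to the boundaries. As $L$ takes cycles to boundaries, $\langle e^{-tL}v_m,v_m\rangle=1$. In the ultraproduct we get $\langle e^{-t\nu}P_tv,v\rangle=1$, where $v$ is orthogonal to the boundaries and $P_tv$ is a cycle in $H^0$ of norm at most $1$. Thus $e^{-t\nu}$ has norm at least $1$ on $\cH_i$, for every $t>0$. This contradicts Lemma~\ref{lem:spectrum}.
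\end{proof}

\subsection{Vanishing of torsion}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $M$ be finitely generated with sheaf $\cF$. The submodule $WM$ is finitely generated and torsion, hence negligible, and so we may assume that $WM=0$.

Let $K$ be the Koszul algebra $A\otimes\bigwedge W$. Start from a surjection $K\otimes E\to M$, and successively adjoin free $K$-generators to make it a resolution on $U$. By the hypothesis on $\cF$ and quasi-compactness, a representation of finite length suffices at each step. We obtain a complex $C$ as in Proposition~\ref{prop:exact}, and a surjection $\rH_0(C)\to M$ with torsion kernel.

Put $\Theta_j=\rH^0_\fb(\rH_j(C))$, so that $\Theta_j=\rH_j(C)$ for $j>0$. It suffices to show that all the $\Theta_j$ are negligible. If not, then by the proposition there is a largest $t$ for which $\Theta_t$ is not.

Take non-zero elements of $\Theta_t$ along an admissible sequence. Multiply each by elements of $Q_1\cdots Q_p$, keeping it non-zero, until it is killed by $\fb$. After at most $p-1$ further multiplications by variables, it is killed by some $Q_j$. The multidegrees are still admissible. Passing to a subsequence, we get non-zero classes $v_m\in\Theta_t$ killed by a fixed $Q=Q_j$.

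The Koszul complex on $Q$ gives a double complex
\[
C\to C[Q]\to C\big[{\textstyle\bigwedge^2}Q\big]\to\cdots\to C\big[{\textstyle\bigwedge^{i_0}}Q\big].
\]
Let $D$ be its total complex, indexed so that it begins in degree $0$. Its terms are finitely generated and free, and it inherits homotopies for $W$.

Multiplication by an element of $Q$ is null-homotopic on $\cF[\bigwedge^\bullet Q]$, so this complex is locally split exact on $U$. Hence $D$ resolves a sheaf that is locally a summand of $\cF[\bigwedge^{i_0}Q]$. The functor $[E]$ is exact and preserves finitely generated free $A_x/(N)$-modules, because $A_x/(N)$ is a polynomial ring over its degree $0$ part. So this sheaf is again $(W,r)$-tame, and $\rH_{t+i_0}(D)$ is negligible.

On the other hand, let us try to lift $v_m$ along $\rH_{t+i_0}(D)\to\rH_t(C)$. The first obstruction vanishes, as $Qv_m=0$. The others lie in $\Theta_{t+q}[\bigwedge^{q+1}Q]$ for $0<q<i_0$, and so vanish for $m\gg0$ by the choice of $t$. Thus $v_m$ lifts, which is a contradiction.
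\end{proof}

\section{A result on resolution of singularities} \label{sec:res}

The aim of this section is the following theorem.

\begin{theorem} \label{thm:res}
Let $Z$ be a connected manifold with boundary, and let $X\to Z$ be a morphism of $\GL$-schemes. Let $X^\circ\subset X$ be a stable, schematically dense open subset which is a connected manifold with boundary. Assume that either
\begin{enumerate}
\item[(a)] $Z$ is a point, or
\item[(b)] $X^\circ$ is the inverse image of the interior of $Z$, and is log smooth over it.
\end{enumerate}
Then there are blow-ups $X'\to X$ and $Z'\to Z$, along ideals that are trivial on $X^\circ$ and on the interior of $Z$, such that $X'\to Z'$ is a log smooth morphism of manifolds with boundary. The boundaries are unchanged over these open sets, the map $Z'\to Z$ is monomial, and the two ideals become monomial. Moreover, any finite set of finitely generated ideals on $X$ that are monomial on $X^\circ$ can be made monomial on $X'$.
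\end{theorem}

We prove the two cases together. Case (a) is used in the proof of case (b).

\subsection{Toric operations}

Suppose that a $\GL$-scheme $Y$ is locally smooth over affine toric varieties, not necessarily normal, and that the monomials on different charts agree up to units. Resolution of singularities of ordinary varieties can be carried out by a sequence of blow-ups that commutes with smooth morphisms and is trivial over the smooth locus \cite[Theorem~3.36]{Ko}. On a toric variety, it blows up ideals generated by monomials. On $Y$, such an ideal is determined by its restriction to the reduction, and so these blow-ups glue. The result is a manifold with boundary, which we call the {\bf toric resolution} of $Y$.

From now on, let $Y\to Z$ be a log smooth morphism of manifolds with boundary. Put $\cC=Z\times_{\cB_Z}\cB_Y$, and let $\Omega$ be the locally free sheaf of relative logarithmic differentials.

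Let $Z'\to Z$ be a monomial blow-up that is trivial over the interior. Take the closure of the open point in the toric stack $\cB_{Z'}\times_{\cB_Z}\cB_Y$. Blow up any ideal that is generated by monomials and trivial over the interior of $Z$, and resolve to get $\cB'$. Put $\cC'=Z'\times_{\cB_{Z'}}\cB'$ and $Y'=Y\times_\cC\cC'$. Then $Y'\to Z'$ is log smooth, $Y'\to Y$ is a blow-up that is trivial over the interior of $Z$, and $\Omega$ pulls back to $\Omega$. We call a composite of such operations a {\bf base change}.

Granting case (a), a finitely generated ideal of $\cC$ that is trivial over the interior of $Z$ becomes monomial after a base change. To see this, write $\cC=[C/T]$, with $T$ the torus of $\cB_Y$. The ideal is generated by $T$-eigenvectors on $C$, so it is a finite sum of Laurent monomials times ideals of $Z$. We may enlarge these ideals so that they contain a power of the ideal of the boundary. Make them monomial using case (a), and then blow up the sum.

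\subsection{Weighted frames}

Let $\cJ$ be a finite set of pairs $(J_i,t_i)$, where $J_i$ is a finitely generated ideal on $Y$ and $t_i\in\bQ\cap(0,1]$. Write $V(\cJ)=\bigcap V(J_i)$. A {\bf filtration} is a decreasing family of ideals $(F_t)_{t\in\bQ}$ with $F_tF_{t'}\subset F_{t+t'}$ and $F_0=\cO$. It {\bf contains} $\cJ$ if $J_i\subset F_{t_i}$ for all $i$. It is {\bf proper} at $x$ if $F_t\subset\fm_x$ for all $t>0$; otherwise it is trivial near $x$.

A {\bf frame} $\cQ$ on a chart of level $u$ consists of $u$-representations $Q_w\subset\cO$, for finitely many $w\in\bQ\cap(0,1]$, and $\Omega_0\subset\Omega$, such that
\[
\Omega=\cO\otimes\Big(\Omega_0\oplus\bigoplus_w dQ_w\Big)
\]
and $d$ is injective on each $Q_w$. Let $Q_{b,w}$ be the degree $b$ part of $Q_w$. Choose bases of weight vectors for the diagonal torus. The dual basis consists of derivations, which we call the derivations of $\cQ$. Each has a {\bf weight} $w(\partial)$, equal to $0$ on the part dual to $\Omega_0$. Each also has a {\bf degree}, namely the amount by which it lowers degrees.

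A filtration is {\bf adapted} to $\cQ$ if $Q_w\subset F_w$ and $\partial F_t\subset F_{t-w(\partial)}$ for all $w$, $t$ and $\partial$. This does not depend on the complement $\Omega_0$. Let $F(\cQ)$ be the smallest adapted filtration containing $\cJ$. It is generated by the $Q_w$, together with the elements $Df$ in index $t_i-w(D)$, where $f\in J_i$ and $D$ is a product of derivations of $\cQ$. These elements have bounded degree, so $F(\cQ)$ is finitely generated.

We will use the following {\bf exchange property}. Let $F$ be adapted to $\cQ$ near $x$, and let $Q'$ be a summand of $Q_{b,w}$. Suppose that $Q''\subset F_w$ has degree $b$, and that $dQ''$ projects isomorphically onto $dQ'$ at $x$. Then $F$ is adapted to the frame obtained by replacing $Q'$ with $Q''$. Indeed, $\partial Q''\subset F_{w-w(\partial)}$ for all $\partial$, and one need only solve for $dQ'$.

Fix $b\ge0$ and $w>0$. For a derivation $\partial$ of $\cQ$, put $\cost(\partial)=w(\partial)$ if $\partial$ has degree $>b$, and $\cost(\partial)=\max(w(\partial),w)$ if it has degree $b$. Let $K^{b,w}$ be the smallest filtration containing $\cJ$ such that $\partial K_t\subset K_{t-\cost(\partial)}$ for all $\partial$ of degree $\ge b$. We say that $\cQ$ is {\bf forced} if
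\[
Q_{b,w}\subset K^{b,w}_w\qquad\text{for all $b$ and $w$.}
\]

\begin{lemma} \label{lem:level}
Let $D$ be a product of derivations of $\cQ$, and let $f\in J_i$. Then $Df$ is a linear combination of elements $D'f'$, where $f'\in J_i$, and the factors of $D'$ have the same weights and degrees at level $u+1$ as those of $D$ have at level $u$. In particular, a forced frame remains forced when the level is raised.
\end{lemma}

\begin{proof}
Choose an index $n>u+1$ that occurs in neither $D$ nor $f$. Let $D'$ be obtained from $D$ by exchanging the indices $u+1$ and $n$. Let $g_c\in G(u)$ be given by $e_{u+1}\mapsto e_{u+1}+ce_n$ and $\bar e_{u+1}\mapsto\bar e_{u+1}+c\bar e_n$. For some $k$, the operator $g_c^{-1}D'g_c$ equals $c^kD$ plus terms that lower the degree in the index $n$. These terms kill $f$. So $g_c(Df)=c^{-k}D'(g_cf)$ for $c\ne0$. The left side is a polynomial in $c$ with constant term $Df$, which proves the first statement. The second follows, as lowering $b$ does not increase costs.
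\end{proof}

The dimension of the level $n$ part of $Q_w$ is a polynomial in $n$ for $n\ge u$. Let $\inv(\cQ)$ be the family of its coefficients, indexed by the pairs $(b,w)$, where $b$ is the exponent of $n$. This does not change when the level is raised. We list the pairs in decreasing lexicographic order, and compare invariants lexicographically.

\begin{lemma} \label{lem:compare}
Let $\cQ$ be a forced frame near $x$. Let $F$ be a filtration that contains $\cJ$, is proper at $x$, and is adapted to a frame $\cQ'$ near $x$ with $\inv(\cQ')\le\inv(\cQ)$. Then $\inv(\cQ')=\inv(\cQ)$, and $F$ is adapted to $\cQ$ near $x$.
\end{lemma}

\begin{proof}
Raise the level so that it is common to $x$, $\cQ$ and $\cQ'$. We go through the pairs $(b,w)$ in order, and change $\cQ'$ so that $Q'_{b,w}=Q_{b,w}$. Suppose this has been done for all earlier pairs. The inequality of invariants then says that the dimension polynomial of $Q'_{b,w}$ has no larger a coefficient of $n^b$ than that of $Q_{b,w}$.

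Let $\partial$ be a derivation of $\cQ$ of degree $\ge b$, and apply it to the functions in $\cQ'$. It kills those that have already been treated, except possibly for its own dual basis vector. The others have either degree $<b$, or degree $b$ and weight $\le w$. It kills the former, and it kills the latter too if its degree exceeds $b$. Hence $\partial F_t\subset F_{t-\cost(\partial)}$, and so $Q_{b,w}\subset K_w^{b,w}\subset F_w$.

Since $F$ is proper, it follows that $dQ_{b,w}$ lies in $\bigoplus_{w'\ge w}dQ'_{b,w'}$ at $x$. It therefore injects into $dQ'_{b,w}$, and this injection is an isomorphism by the inequality above. Now use the exchange property.
\end{proof}

\begin{lemma} \label{lem:exist}
Near each point $x\in V(\cJ)$ there is a forced frame $\cQ$ such that $F(\cQ)$ is proper at $x$.
\end{lemma}

\begin{proof}
Choose $Q\subset\fm_x$ mapping isomorphically onto the image of $d\colon\fm_x\to\Omega|_x$. Complete $dQ$ to a basis using logarithmic differentials of boundary equations. The dual derivations commute, and those dual to the logarithmic differentials take values in $\fm_x$. Give $Q$ weight $1$. Then $F(\cQ)$ is proper.

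We now lower the weights, keeping $F(\cQ)$ proper. At each stage, some summands of $Q$ have been {\it settled}, and these either satisfy the forcing condition or have weight $0$. If $b$ is the largest degree of an unsettled summand, then the unsettled summands of degree $b$ have a common weight $\omega$, and those of lower degree have weight $1$. The settled summands have degree $>b$, or degree $b$ and weight $\ge\omega$.

Properness means that $w(D)\ge t_i$ whenever $f\in J_i$ and $(Df)(x)\ne0$. Write $w(D)=\sigma+m\omega$, where $m$ counts the unsettled factors of degree $b$. Only finitely many values $\sigma<t_i$ occur. Lower $\omega$ to the maximum of the corresponding numbers $(t_i-\sigma)/m$, or to $0$ if there are none. In the second case, settle all the summands of degree $b$.

In the first case, take $D$ and $f$ attaining the maximum. The product $D$ has no factor of degree $<b$, since $\sigma<1$ and $(Df)(x)\neq0$. Write $D=\partial D'$, with $\partial$ unsettled of degree $b$. Then $D'f\in K^{b,\omega}_\omega$, and its differential at $x$ has a non-zero component along the unsettled summands of degree $b$. So there is a simple subrepresentation $Q''\subset K^{b,\omega}_\omega$ of degree $b$ with the same property. As $K^{b,\omega}\subset F(\cQ)$, we may exchange a summand for $Q''$, and settle it.

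The exchange does not alter the derivations of degree $>b$, and it alters those of degree $b$ only by multiples of unsettled ones, which have the least cost. So the filtrations $K$ attached to settled summands do not change. They do not change when $\omega$ is lowered either. The process ends, as $Q$ has finite length.
\end{proof}

By Lemma~\ref{lem:compare}, the invariant and the germ of $F(\cQ)$ in Lemma~\ref{lem:exist} depend only on $x$. Denote them by $\inv(x)$ and $F^x$. The same lemma shows that if $\cQ$ is any forced frame, then $\inv(x)\ge\inv(\cQ)$ at all points $x\in V(\cJ)$ of its chart, with equality exactly where $F(\cQ)$ is proper.

By quasi-compactness, $\inv$ attains a minimum on $V(\cJ)$, if this set is non-empty. The filtrations $F(\cQ)$ with minimal invariant glue, together with the trivial filtration, to a filtration $F$ on $Y$. We call it the {\bf canonical filtration}, and we call the closed set where it is proper the {\bf center}. It is stable under $G$, and under any torus acting on the data. Near each point it is also stable under $\fg(u)$ for $u\gg0$. Since $\fg(u)$ and the even part of $\fg$ generate $\fg$, it is $\fg$-stable.

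\subsection{The algorithm}

\begin{lemma} \label{lem:monomial}
Suppose that $Z$ is a point, or that the center lies over the boundary of $Z$. After a base change, $F$ is locally generated by the spaces $Q_w$ of a forced frame, together with monomials in the boundary equations.
\end{lemma}

\begin{proof}
Forced frames pull back to forced frames under a base change, and so $F$ pulls back to the canonical filtration. By quasi-compactness, it suffices to treat one frame with $F=F(\cQ)$. Let $I$ be the ideal generated by the $Q_w$, and put $H=V(I)$. This is smooth over $\cC$.

It is enough to show that the ideals $F_t\cO_H$ are generated by monomials. Indeed, let $\epsilon=\sum y\partial_y$, summed over a basis of the $Q_w$. The operator $\pi=\prod_{j=1}^{k-1}(1-\epsilon/j)$ preserves $F_t$, maps $I$ into $I^k$, and multiplies a monomial by a function that is a unit along $H$. For $k\gg0$ we have $I^k\subset F_t$. Thus a monomial in $F_t+I$ lies in $F_t$. Moreover,
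\[
F_t\cap I\subset\epsilon F_t+I^k\subset\sum_wQ_wF_{t-w},
\]
and we conclude by induction on $t$.

Fix one of the finitely many ideals $\fc=F_t\cO_H$ with $0<t\le1$. It is stable under the relative logarithmic derivations of $H$. If $Z$ is a point, Taylor expansion shows that $\fc$ is generated by monomials, and we are done.

In the other case, $\fc$ is trivial over the interior of $Z$. For $\xi\in\fg$, the derivation $\xi-\sum(\xi y)\partial_y$ preserves $F$ and $I$, and so it preserves $\fc$. Write $\cC=[C/T]$. Locally, $H\times T\to C$ is smooth, and $\fc$ is stable under all lifts of elements of $\fg\oplus\operatorname{Lie}(T)$.

Since $\fc$ is stable under relative derivations, its completions are extended from $C$, and are constant along connected components of fibers. Set the relative coordinates that are odd or of positive degree equal to $0$, and the others equal to constants. Finitely many choices of constants suffice to meet every component of every fiber. We obtain an \'etale map $B\to C$, and it is enough to make $\fc$ monomial on $B$. The Lie algebra $\fg\oplus\operatorname{Lie}(T)$ acts on $B$ and preserves $\fc$.

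For a base change, let $C_1\to C$ be the corresponding blow-up, and put $B_1=B\times_CC_1$. Divide $\fc\cO_{B_1}$ by the highest possible powers of the connected components of the boundary of $B_1$, to get an ideal $\fc'$. Let $\Sigma\subset C$ be the closure of the image of $V(\fc')$. It is stable under $G\times T$, since its ideal is stable under their Lie algebras. By Theorem~\ref{thm:known}(a), we may choose the base change so that $\Sigma$ is minimal. We must show that $\Sigma$ is empty.

Suppose not, and choose a finitely generated $T$-stable ideal $\fa$ with zero set $\Sigma$. After a further base change, $\fa$ is invertible on $C_1$, and so $\fa^n\subset\fc'$ for some $n$. Choose a chart $C^\circ$ of $C$ meeting $\Sigma$, such that $B$ is finite \'etale of constant degree $m$ over $\Sigma\cap C^\circ$. Over $C^\circ$, and modulo $\fa^{nm}$, the ideal $\fc'$ has $m$ conjugates $\fc_1,\ldots,\fc_m$, defined \'etale locally on $C_1$. Let $\fe_j$ be the sum of all products of $j$ of them with distinct indices. These ideals descend, and they are finitely generated and stable under $\fg\oplus\operatorname{Lie}(T)$. They therefore extend to finitely generated $T$-stable ideals of $C_1$ containing $\fa^{nm}$.

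Make the $\fe_j$ monomial by another base change, and pass to the completion at a point over $\Sigma\cap C^\circ$. Since $\fe_1$ is principal, it equals one of the conjugates, say $\fc_1$. Then $\fe_2=\fc_1(\fc_2+\cdots+\fc_m)$, so $\fc_2+\cdots+\fc_m$ is monomial and equals one of its terms. Continuing in this way, we see that all the conjugates are monomial. The new $\Sigma$ thus misses $C^\circ$, which contradicts minimality.
\end{proof}

Suppose that $F$ is as in Lemma~\ref{lem:monomial}. Let $n$ be a common denominator for the weights and the $t_i$. Following \cite{Wl}, form
\[
\Spec_Y\bigoplus_{i\in\bZ}F_{i/n}\,s^{-i},
\]
and remove the {\bf vertex}, that is, the common zero set of the terms with $i>0$. Locally, we have adjoined $s$, the elements $y'=s^{-nw}y$ for $y\in Q_w$, and some Laurent monomials in $s$ and the boundary equations. The result is thus locally smooth over toric varieties. Let $Y'$ be its toric resolution, and put $J_i'=s^{-nt_i}J_i\cO_{Y'}$. We call $(Y',\cJ')$ the {\bf canonical blow-up}. It carries a new action of $\bG_m$, with finite stabilizers.

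The map $Y'\to Z$ is log smooth. A frame $\cQ$ with $F=F(\cQ)$ gives a frame $\cQ'$ on $Y'$ with the same invariant, consisting of the $y'$ and of $\Omega_0\oplus\bC\,ds/s$. Its derivations include the $s^{nw(\partial)}\partial$. Since cost is at least weight, the new filtrations $K'$ satisfy $s^{-nt}K_t\subset K'_t$ for $t\in\frac1n\bZ$. Thus $\cQ'$ is forced if $\cQ$ is. Likewise $s^{-nt}F_t\subset F(\cQ')_t$. As we have removed the vertex, $F(\cQ')$ is nowhere proper.

Hence {\it the invariant strictly increases over the center}. Elsewhere $Y'=Y\times\bG_m$, and the invariant is unchanged. We call base changes and products with $\bG_m$ {\bf neutral steps}.

\begin{proposition} \label{prop:stop}
A sequence of canonical blow-ups and neutral steps contains only finitely many canonical blow-ups.
\end{proposition}

\begin{proof}
We use induction on the largest degree $e$ in a basis of $\Omega$, which does not increase along the sequence. For the sake of the induction, we allow the data to be only $\fg(u)$-equivariant.

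We first show that the part of the minimal invariant with $b=e$ is eventually constant. If $e>0$, the total multiplicity of the weights in degree $e$ is bounded by that of $\Omega$. If $e=0$, the rank of $\Omega$ grows by one with each factor $\bG_m$. However, the vector fields of these factors are independent and preserve $F^x$, so they annihilate the $dQ_w$ at $x$. The total multiplicity is thus bounded in this case too.

By the proof of Lemma~\ref{lem:exist}, each weight in degree $e$ has the form $(t_i-\sigma)/m$, where $m\ge1$ and $\sigma$ is a sum of larger weights. Once the larger weights are fixed, such numbers satisfy the ascending chain condition. The minimal invariant never decreases. So the largest weight and its multiplicity stabilize, then the next, and so on. If $e=0$, this completes the proof.

Let $e>0$, and assume that this part of the minimal invariant is constant from the start. Call a point {\it relevant} if its invariant has this part in degree $e$. All points of centers are relevant, and relevant points lie over relevant points. By quasi-compactness, it suffices to work over a chart given by Lemma~\ref{lem:exist} at a relevant point. This chart is a product $H\times\bA_y\times\bA_z$, where $y$ and $z$ are the relative coordinates of degree $e$ of positive and zero weight. Here $H$ is log smooth over $Z$, and its sheaf $\Omega$ is generated in degrees $<e$.

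Expand each $f\in J_i$ as $\sum c_{\beta\gamma}y^\beta z^\gamma$. Let $\cJ_H$ consist of the ideals generated by the $c_{\beta\gamma}$, with index $t_i-w(\beta)$, whenever this is positive. Let $K$ be the smallest filtration that contains $\cJ$ and satisfies $\partial K_t\subset K_{t-w(\partial)}$ for $\partial=\partial_y,\partial_z$. Since the $y$ are forced, $y\in K_{w(y)}$. Taylor's formula then shows that $K$ contains $\cJ_H$. By Lemma~\ref{lem:level}, the same filtration $K$ is obtained at any higher level using only derivations that have degree $e$ at that level.

We claim that a point $x=(h,y_0,z_0)$ is relevant if and only if $y_0=0$ and $h\in V(\cJ_H)$. We also claim that, in this case, $F^x$ is generated by the $y$ and $F^h$, and $\inv(x)-\inv(h)$ is the constant contributed by the $y$.

If $x$ is relevant, then the steps with $b=e$ in the proof of Lemma~\ref{lem:compare} show that $K\subset F^x$. So $y_0=0$ and $h\in V(\cJ_H)$. Conversely, given such a point, take a frame at $h$ as in Lemma~\ref{lem:exist}, and adjoin the $y$ and $dz$. The resulting frame is forced, because $K\subset K^{b,w}$ for $b<e$. Its filtration is generated by the $y$ and $F^h$, and so is proper. This proves the claims.

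Thus a canonical blow-up induces either the canonical blow-up of $(H,\cJ_H)$ or, if its center misses the chart, the product with $\bG_m$. Call the result $H'$. Before the vertex is removed, the new space is again a product, with coordinates $y'=s^{-nw}y$ and $z$. The $y'$ are forced, and the coefficients of $\cJ'$ give the transform of $\cJ_H$. Relevant points have $y'=0$ and are not on the vertex, and so they lie in $H'\times\bA_{y'}\times\bA_z$. Neutral steps also preserve the product structure. We therefore obtain a sequence of steps starting from $H$, and the inductive hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
{\it Step 1: embedding.} Extend the ideals of the boundary components of $X^\circ$ to $X$. By blow-ups that are trivial on $X^\circ$, make these ideals and the given ones invertible. Each given ideal differs from a product of the extended ideals by a Cartier divisor that misses $X^\circ$. After blowing up the sum of the two ideals, this divisor is a difference of effective divisors that miss $X^\circ$. We thus have effective Cartier divisors $D_i$ on $X$ which induce the boundary of $X^\circ$, and it suffices to make the $D_i$ monomial.

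Twists of the $\cO(-D_i)$ define maps from $X$ to projective spaces, so the $\cO(D_i)$ are pulled back from a product of projective spaces. Using the canonical sections, embed $X$ in the product of $Z$ with the total space of the sum of these line bundles. Let $Y$ be an open subset in which $X$ is closed. Its boundary comes from that of $Z$ and from the zero sections. Choose a finitely generated ideal $J$ with zero set $X$ that agrees with the ideal of $X$ near $X^\circ$, and put $\cJ=\{(J,1)\}$.

{\it Step 2: running the algorithm.} Near $X^\circ$, the ideal $J$ is generated by the space $Q_1$ of a forced frame with no other positive weights. So $\inv$ is constant on $X^\circ$, and $F^x$ is the $J$-adic filtration there. As long as the center misses the inverse image of $X^\circ$, we can apply Lemma~\ref{lem:monomial} and take the canonical blow-up. By Proposition~\ref{prop:stop}, the center eventually meets this inverse image. It then contains it, as well as its schematic closure $\overline X$.

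Near a point of $\overline X$, the submanifold $H$ cut out by the $Q_w$ contains $\overline X$, and agrees with it on a non-empty open set. Hence $H=\overline X$ near that point. Thus $\overline X$ is a manifold with boundary, it is log smooth over the new base $Z'$, and the $D_i$ are monomial on it. The product $T$ of the groups $\bG_m$ acts on $\overline X$ with finite stabilizers, and over $X^\circ$ it makes $\overline X$ a torsor.

{\it Step 3: removing stabilizers.} We use the torific blow-up of \cite{AdJ}. Let $n$ kill all the stabilizers. For each character $\chi$ of $T$ modulo $n$, let $I_\chi$ be the ideal generated by the local eigenfunctions of class $\chi$. It is finitely generated, and trivial over $X^\circ$. Blow up all the $I_\chi$.

Let $x\in\overline X$ have stabilizer $S$. Every character of $T$ that is trivial on $S$ is realized by a unit near $x$. Choose eigenfunctions $y$ such that the $y$ and the boundary equations $\sigma$ on which $S$ acts non-trivially form a basis of the non-invariant part of $\fm_x/\fm_x^2$. The $dy$ are part of a basis of $\Omega$. Near $x$, the ideal $I_\chi$ is generated by the monomials in the $y$ and $\sigma$ of class $\chi|_S$.

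At a point over $x$ on the blow-up, each $I_\chi$ is generated by one such monomial $m_\chi$. A coordinate $y$ dividing some $m_\chi$ must generate the ideal of its own class, since otherwise we could replace it by a proper divisor. We may therefore assume that the $m_\chi$ are monomials in the $\sigma$ and in finitely many even coordinates $y_0$, which are themselves among the $m_\chi$. The blow-up is then obtained by adjoining Laurent monomials in $\sigma$ and $y_0$, together with the ratios $y/m_{\chi(y)}$ for the remaining $y$.

These ratios are $S$-invariant. So the blow-up is locally smooth over a toric variety, and stabilizers act trivially on the relative coordinates. The same description therefore applies to its quotient by $T$, with the toric variety replaced by a finite quotient. The monomials are Laurent monomials in globally defined divisors, so they agree on overlaps. Let $X'$ be the toric resolution of the quotient. The logarithmic differentials of $Z'$ are part of a basis throughout, and so $X'\to Z'$ is log smooth.

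{\it Step 4: $X'$ is a blow-up.} Each step above is, up to a torsor, an ordinary blow-up or the complement of the vertex for a finitely generated filtration $F$. Stabilizers are finite, so on quotients by the torus each step is the $\Proj$ of the invariants in $\bigoplus_{i\ge0}F_{i/n}$. This algebra is finitely generated, and so a Veronese subalgebra is a Rees algebra. Each step is thus a blow-up along an ideal that is trivial on $X^\circ$ and becomes monomial on $X'$. The same is then true of the composite, and likewise of $Z'\to Z$.
\end{proof}

\section{The main theorem} \label{sec:main}

We return to the notation of \S\ref{sec:complex}. The number $p$ and the representations $Q_j$ will vary.

\begin{definition}
Let $Y_q\subset\bP_1\times\cdots\times\bP_q$ be a closed submanifold with boundary. A sheaf $\cF$ is {\bf good over} $Y_q$ if there are
\begin{itemize}
\item closed $\GL$-subschemes $Y_j\subset Y_{j-1}\times\bP_j$ for $q<j\le p$,
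\item maps of stacks $\cB_p\to\cdots\to\cB_q=\cB_{Y_q}$, each stack being the quotient of an ordinary affine scheme of finite type by a torus, and
\item compatible invariant maps $Y_j\to\cB_j$,
\end{itemize}
such that each map $Y_j\to Y_{j-1}\times_{\cB_{j-1}}\cB_j$ is smooth, and $\cF$ is the pullback to $Y_p$ of a coherent sheaf on $\cB_p$, twisted by a line bundle.
\end{definition}

Note that $Y_p\to\cB_p$ is smooth, and hence flat. So if $\fa$ is a monomial ideal on $Y_q$, then $\fa\cF$, $\cF/\fa\cF$, and $\cF$ modulo its $\fa$-power torsion are again good. Goodness is preserved by pulling back all the data along a monomial map $Y_q'\to Y_q$. If $Y_q$ is log smooth over a closed submanifold $Y_{q-1}$ of $\bP_1\times\cdots\times\bP_{q-1}$, then a sheaf that is good over $Y_q$ is good over $Y_{q-1}$.

\begin{lemma} \label{lem:one}
A sheaf $\cF$ that is good over a submanifold $Y_1\subset\bP_1$ is not defective.
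\end{lemma}

\begin{proof}
We verify the hypotheses of Theorem~\ref{thm:tame}. Replace each $Y_j$ by the corresponding punctured cone in $\Spec(A_j)$, and let $I_j$ be its ideal. Fix a point $x\in Y_p$. Call the part of a $u$-representation that is odd or of positive degree its {\it essential part}. As the stacks $\cB_j$ are even and finite dimensional, the essential part of the cotangent space of $Y_{j-1}$ injects into that of $Y_j$.

Choose $N_j\subset I_j$ mapping isomorphically onto the image of $I_j$ in $Q_j$ under $\partial_j$ at $x$. Near $x$, the scheme $Y^+=V(N)$ is smooth and contains $Y_p$. By induction on $j$ and the injectivity just noted, $Y^+$ and $Y_p$ have the same essential cotangent space at $x$.

Write $\cB_p=[B/T]$. Near $x$, the scheme $Y_p\times T$ is smooth over $B$. Let $Q'$ be the essential part of a system of relative coordinates, and lift it to $Y^+\times T$. Then $\cF$ is flat over $\Spec\Sym(Q')$. Also, $Y^+\times T$ is smooth over $\Spec\Sym(Q')$ near $x$, and its fibers are ordinary smooth varieties of some dimension $r$.

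Restricting to the identity of $T$, we see that $Y^+$ and $Y_p$ have the same coordinates of positive degree. So, on a chart, $\cF$ is extended from a finitely generated module over the degree $0$ part of $\cO_{Y^+}$. It therefore has a resolution by finitely generated free modules over $\cO_{Y^+}$ and, using the Koszul complex on $N$, over $A$. By flatness, the groups $\Tor_i(\cF,\bC)$ over $\cO_{Y^+}$ can be computed on the fibers, and so they vanish for $i>r$ at every point near $x$.

Thus Definition~\ref{def:tame} holds on a neighborhood of $x$, with the same $N_j$ and $r$. By quasi-compactness, finitely many choices suffice. Take $W_j\subset I_j$ to contain all the $N_j$ that occur.
\end{proof}

\begin{lemma} \label{lem:devissage}
Let $\cF$ be defective and good over $Y_2$.
\begin{enumerate}
\item[(a)] If $\cF$ is killed by a monomial ideal $\fa$, then there is a defective sheaf that is good over a component of the boundary of $Y_2$ contained in $V(\fa)$.
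\item[(b)] Let $\cY\to Y_2\times\bA^1$ be a blow-up along an ideal that is trivial where the coordinate $t$ is non-zero. Suppose that $\cY$ is a manifold with boundary, on which $(t)$ is monomial, and that $\cY\to Y_2$ is monomial. Then there is a defective sheaf that is good over a component of the boundary of $\cY$ contained in $V(t)$. Here $\bP_2$ may change, but the map to $\bP_1$ is the given one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a finitely generated module with sheaf $\cF$ that has non-zero torsion elements $v$ along an admissible sequence $(k_1,\ldots,k_p)$.

(a) If $M'\subset M$, then each $v$ either lies in $M'$ or has non-zero image in $M/M'$. Filter $M$ by successively multiplying by finitely generated ideals that induce the factors of $\fa$. One of the graded pieces then has a defective sheaf. It is killed by the ideal of a component, and we restrict all the data to that component.

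(b) Choose $Q'\subset A_{(e_1,e_2,0,\ldots,0)}\otimes\bC[t]$ generating the ideal that is blown up, with $e_1>0$. We may assume that $Q'$ contains $t^nA_{(e_1,e_2,0,\ldots,0)}$ for some $n$. Multiplying by $Q_2$, we may assume that $\cY$ embeds in $\bP_1\times\bP(Q')\times\bA^1$, and that $e_1k_2/e_2\le k_1/2$ along the sequence. Passing to a subsequence, write $k_2=e_2k'+\rho$, where $\rho$ is constant and exceeds the second coordinates of the multidegrees of the generators of $M$.

Let $M_\rho$ be the part of $M$ whose multidegree has second coordinate $\rho$, and put
\[
M'=\bigoplus_{k\ge0}(Q')^kM_\rho[t]\subset M[t].
\]
This is a finitely generated module over $\Sym(Q_1\oplus Q'\oplus Q_3\oplus\cdots\oplus Q_p)[t]$. Its sheaf is a twist of the pullback of $\cF$ to $Y_p\times_{Y_2}\cY$, modulo $t$-power torsion.

Far along the sequence, we have $t^{nk'}v\in M'$. Take the least $c\ge0$ with $t^cv\in M'$. Then $t^cv$ gives a non-zero torsion element of $M'/tM'$, of multidegree $(k_1-e_1k',k',k_3,\ldots,k_p)$. This sequence is admissible. Now filter $M'/tM'$ as in (a).
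\end{proof}

\begin{proposition} \label{prop:two}
A sheaf that is good over a submanifold $Y_2\subset\bP_1\times\bP_2$ is not defective.
\end{proposition}

\begin{proof}
Fix $\bP_1$. Among all counterexamples, with any $p$ and any $Q_2,\ldots,Q_p$, choose one for which the closure $Z$ of the image of $Y_2$ in $\bP_1$ is minimal. We may assume that $Y_2$ is connected. Then $Z$ is irreducible, and we give it its prime structure. We improve the counterexample twice, and then derive a contradiction.

{\it Step 1: we may assume that $Y_2$ maps to the scheme $Z$.} By Proposition~\ref{prop:generic}(b), there is a finitely generated ideal $I$, with zero set $Z$, that agrees with the ideal of $Z$ on a dense open subset. Blow up $I+(t)$ on $Y_2\times\bA^1$. Apply Theorem~\ref{thm:res}(a), with $X^\circ=\{t\ne0\}$, to get $\cY$ as in Lemma~\ref{lem:devissage}(b).

Since $I\cO_{Y_2}$ consists of nilpotents, the ideal $I+(t)$ is generated by $t$ on $\cY$. So all components of $V(t)$ map to the scheme $V(I)$. The component produced by the lemma dominates $Z$, by minimality. As it is a connected manifold, it maps to the scheme $Z$.

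{\it Step 2: we may assume that $Y_2$ is log smooth over a blow-up of $Z$.} Apply Proposition~\ref{prop:generic} to $Y_2$ and to the intersections of its boundary components. We get a stable dense open manifold $Z^\circ\subset Z$ over which $Y_2$ is log smooth. By Theorem~\ref{thm:res}(a), $Z$ has a blow-up that is a manifold with interior $Z^\circ$. Apply Theorem~\ref{thm:res}(b) to the strict transform of $Y_2$. We get a log smooth map $Y'\to Z'$, where $Y'\to Y_2$ is monomial.

Here $Z'$ is the blow-up of an ideal $J$ on $Z$, and $Y'$ is the blow-up of an ideal $\fa$ on $Y_2$. Both ideals become monomial. Multiplying them by an ideal that defines $Z\setminus Z^\circ$ and is monomial on $Z'$, we may assume that their zero sets are exactly $Z\setminus Z^\circ$ and its inverse image.

Let $X$ be the blow-up of $\fa+(t)$ on $Y_2\times\bA^1$. The open set on which $\fa$ generates this ideal is the total space of a line bundle over $Y'$. Locally it is $\Spec\cO_{Y'}[t']$, with $t=at'$, where $a$ generates $\fa\cO_{Y'}$. Give it the boundary formed by $V(t')$ and the inverse image of the boundary of $Y'$. Its intersection with $Y_2\times\bG_m$ is the part of $Y_2\times\bG_m$ over $Z^\circ$, and the boundaries agree there.

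Apply Theorem~\ref{thm:res}(a), with $X^\circ$ the union of these two open sets, to get $\cY$ as in Lemma~\ref{lem:devissage}(b). One component of $V(t)$ is $Y'$, with its given boundary, and the others lie over $Z\setminus Z^\circ$. By minimality, the lemma produces a defective sheaf that is good over $Y'$. We may thus assume that $Y_2=Y'$.

{\it Step 3: the contradiction.} Let $M$ have sheaf $\cF$, and let $v$ run through non-zero torsion elements along an admissible sequence. Choose $Q'\subset\Sym^e(Q_1)$ generating $J$ on $Z$, such that $Z'$ embeds in $\bP(Q')$. Let $m$ be the largest integer with $v\in(Q')^mM$. Passing to a subsequence, we are in one of three cases.
\begin{itemize}
\item {\it Case 1: $m$ is constant.} Then $J^m\cF/J^{m+1}\cF$ is defective. It is good over $Y_2$ and killed by the monomial ideal $J$. Lemma~\ref{lem:devissage}(a) gives a counterexample over $V(J)$, contrary to minimality.

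\item {\it Case 2: $m\ge\delta k_1$ for some $\delta>0$.} Choose $c>1/\delta$, and put $Q''=Q'\cdot\Sym^c(Q_1)$. Passing to a subsequence, write $k_1=(e+c)k'+\rho$, with $\rho$ constant and large. Then $k'\le m$. So $v$ lies in $\bigoplus_k(Q'')^kM_\rho$, where $M_\rho$ is now the part of $M$ with first coordinate $\rho$. This is a finitely generated module over $\Sym(Q''\oplus Q_2\oplus\cdots\oplus Q_p)$, and $(k',k_2,\ldots,k_p)$ is admissible. Its sheaf is a twist of $\cF$ modulo $J$-power torsion. This sheaf is good over $Z'\subset\bP(Q'')$, contrary to Lemma~\ref{lem:one}.

\item {\it Case 3: $m\to\infty$ and $m/k_1\to0$.} Consider the module
\[
\bigoplus_{k\ge0}(Q')^kM/(Q')^{k+1}M
\]
over $A\otimes\Sym(Q')$. The element $v$ gives a non-zero torsion element of it. Its multidegree is $(k_1-em,k_2,\ldots,k_p)$ together with a new coordinate $m$. The sheaf of this module is $\cF'/J\cF'$, placed on the graph of $Y_p\to\bP(Q')$, where $\cF'$ is $\cF$ modulo $J$-power torsion.

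Passing to a subsequence, we can insert the factor $\bP(Q')$ somewhere after $\bP_1$ so that the multidegrees are admissible. If it goes in second place, then the sheaf is good over $Z'\subset\bP_1\times\bP(Q')$. If it goes later, then the new step in the tower is an isomorphism, and the sheaf is good over $Y_2$. Either way, it is killed by the monomial ideal $J$. Lemma~\ref{lem:devissage}(a) again gives a counterexample over $V(J)$. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $A=\Sym(P)$, with $P$ of finite length. Grade $A$ by placing $P$ in degree $1$. A submodule of $A\otimes E$ is finitely generated if its module of leading forms is, so we need only consider graded modules and graded submodules.

We show that a finitely generated module supported on a stable closed set $Z\subset\bP(P)$ is noetherian, by noetherian induction on $Z$. If $Z$ is empty, the module has finite length by Theorem~\ref{thm:known}(b). Suppose that $Z$ is reducible, and choose finitely generated ideals defining its components. The module is killed by a product of powers of these, and we conclude by induction.

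Now let $Z$ be prime, with ideal $\fp$. It suffices to show that every submodule $K\subset A\otimes E$ containing $\fp\otimes E$ is finitely generated, where $E$ is in degree $1$. Indeed, it then follows that $\fp$ is finitely generated, and that finitely generated $A/\fp$-modules are noetherian. A finitely generated module supported on $Z$ is killed by a power of $\fp$, and so is noetherian as well.

By Proposition~\ref{prop:generic}, there is a stable dense open manifold $Z^\circ\subset Z$ on which $(A\otimes E)/K$ is locally free. By quasi-compactness, we can choose finitely generated $I\subset\fp$ and $K_0\subset K$ that agree with $\fp$ and $K$ along $Z^\circ$, with $V(I)=Z$ and $I\otimes E\subset K_0$. Let $\fa$ be a finitely generated ideal, generated in positive degrees, that defines $Z\setminus Z^\circ$. Put $M=(A\otimes E)/K_0$, and let $\Theta\subset M$ be its $\fa$-power torsion. Then $K/K_0\subset\Theta$, so it suffices to show that $\Theta$ is noetherian.

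Let $S=\Sym_{A/I}(M)$. This is a graded quotient of $\Sym(Q_1)$, where $Q_1=P\oplus E$, and it contains $M$ as a summand. The open set $X^\circ=\Proj(S)\setminus V(\fa)$ is a connected manifold. Apply Theorem~\ref{thm:res}(a) to its schematic closure, making $\fa$ monomial. We obtain $Q_2\subset\Sym^e(Q_1)$, generating an ideal $J\subset S$ with $V(J)=V(\fa S)$, such that the blow-up $Y_2\subset\bP_1\times\bP_2$ of $\Proj(S)$ along $J$ is a manifold.

The sheaf of the Rees algebra $\bigoplus_mJ^m$ is $\cO_{Y_2}$, and so it is not defective by Proposition~\ref{prop:two}. Suppose that $\Theta\cap J^{2m}\ne0$ for all $m$. Choose a non-zero homogeneous element of this space, of degree $n\ge2em$ say. Regarded as an element of $J^m$, it is a torsion element of the Rees algebra of multidegree $(n-em,m)$. These multidegrees form an admissible sequence, which is a contradiction.

Thus $\Theta\cap J^m=0$ for some $m$. By Theorem~\ref{thm:known}(b), we have $\fa^nS\subset J^m$ for some $n$, and so $\Theta$ injects into $M/\fa^nM$. This module is supported on $Z\setminus Z^\circ$, and is therefore noetherian by induction.
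\end{proof}

\end{document}
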